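\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Ll}{\mathcal L}
\newcommand{\J}{\mathbf J}
\newcommand{\uu}{\mathbf u}
\newcommand{\kk}{\mathsf k}
\newcommand{\mm}{\mathsf m}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Logarithmic divergence of the thermal conductivity\\ of 2-d anharmonic crystals with conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider an unpinned crystal on the 2-d square lattice, perturbed by a noise that conserves energy and momentum. Basile, Bernardin and Olla showed that its Green--Kubo conductivity diverges logarithmically when the interaction is harmonic, and obtained only upper bounds when it is not. We prove divergence in the anharmonic case. For even, uniformly convex potentials with bounded derivatives of order two and higher, at any temperature and noise strength, the conductivity at time $t$ lies between $c\log t/(\log\log t)^6$ and $C\log t$. The proof combines the resolvent method with a multiscale expansion of local functions under the non-Gaussian Gibbs measure.
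\end{abstract}

\section{Introduction and main result}

We consider heat transport in a lattice of oscillators on the torus $(\Z/N\Z)^2$. A site $x$ carries a displacement $q_x\in\R$ and a momentum $p_x\in\R$, and the energy is
\[
H=\frac12\sum_xp_x^2+U(q),\qquad U(q)=\sum_bV(\nabla_bq).
\]
Here $b=(x,x+e_i)$ runs over the bonds, $\nabla_bq=\nabla_iq_x=q_{x+e_i}-q_x$, and $q$ is defined up to an additive constant. We assume that
\begin{equation}\label{V}
V\text{ is smooth and even},\qquad \inf V''>0,\qquad V^{(n)}\text{ is bounded for every }n\ge2.
\end{equation}
An example is $V(r)=r^2/2+a\sqrt{1+r^2}$, with any $a>0$. Neighbours exchange their momenta at rate $\gamma>0$. Writing $\partial_x=\partial/\partial q_x$, and $F^b$ for $F$ after the exchange across $b$, the generator is
\[
\Ll=\A+\gamma\Ss,\qquad \A=\sum_x\big(p_x\partial_x-\partial_xU\,\partial_{p_x}\big),\qquad \Ss F=\sum_b(F^b-F).
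\]
The process starts from the invariant measure $\mu\propto e^{-H}$. The total Hamiltonian energy current in direction $e_1$ is
\[
\J=-\sum_xp_x\sigma_x,\qquad \sigma_x=\tfrac12\big(V'(\nabla_1q_x)+V'(\nabla_1q_{x-e_1})\big).
\]
The Green--Kubo conductivity at time $t$ and its Laplace version are
\[
\kappa_N(t)=\frac1{2tN^2}\E\Big[\Big(\int_0^t\J(s)\,ds\Big)^2\Big],\qquad
\hat\kappa_N(\lambda)=\frac1{N^2}\E\big[\J(\lambda-\Ll)^{-1}\J\big].
\]

\begin{remark}
A change of temperature rescales $V$ and preserves \eqref{V}, so temperature one is no restriction. The energy carried by the noise itself only adds a constant to the Green--Kubo formula \cite[Section 3]{BBO}.
\end{remark}

\begin{remark}\label{vector}
In the model of \cite{BBO}, $q_x$ and $p_x$ belong to $\R^2$, the potential is $V_1(\nabla_bq^1)+V_2(\nabla_bq^2)$, and $\J$ is summed over the two components. The noise is $\Ss=\sum_bX_b^2$, where the vector field $X_b$ rotates $\nabla_bp$ at angular speed $2$ and fixes the total momentum of the bond. We call this the vector model.
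\end{remark}

Momentum conservation is expected to make the conductivity infinite in dimensions one and two \cite{LLP}. In $d=2$ the predicted divergence is logarithmic, and it is seen in simulations \cite{LL}. The following heuristic goes back to Alder and Wainwright \cite{AW}. On large scales $\J$ is a product of two conserved fields, momentum and strain. If sound waves of wave number $K$ are damped at rate $\nu|K|^2$, then
\begin{equation}\label{AW}
\hat\kappa(\lambda)\approx\int_{|K|\le1}\frac{dK}{\lambda+\nu|K|^2}\approx\frac{|\log\lambda|}{\nu}.
\end{equation}
The viscosity $\nu$ could diverge for the same reason. For even $V$, however, the only such product in the stress is strain times temperature. It oscillates at the frequency of sound, so $\nu$ should stay finite.

Basile, Bernardin and Olla \cite{BBO} confirmed \eqref{AW} for harmonic $V$ by an explicit computation. For smooth even potentials with $0<c\le V''\le C$ they proved the upper bound $(\log N)^2$ at times of order $N$, and left open whether the conductivity is infinite. To our knowledge, no divergent lower bound was known for an anharmonic lattice in two dimensions. In one dimension, Bernardin and Gon\c calves \cite{BG} obtained one for a noisy chain with exponential interactions. Prosen \cite{Pr} and Doyon \cite{Do} bound Green--Kubo integrals from below with quadratic charges; the divergences in \cite{Do} rest on clustering hypotheses. Our results are the following.

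\begin{theorem}\label{T1}
Assume \eqref{V} and $\gamma>0$. There are $c,C>0$ such that, for every small $\lambda>0$ and all $N\ge N_0(\lambda)$,
\[
c\,\frac{|\log\lambda|}{(\log|\log\lambda|)^3}\le\hat\kappa_N(\lambda)\le C|\log\lambda|.
\]
\end{theorem}

\begin{theorem}\label{T2}
Under the same assumptions, for every large $t$ and all $N\ge N_0(t)$,
\[
c\,\frac{\log t}{(\log\log t)^6}\le\kappa_N(t)\le C\log t.
\]
Both theorems also hold for the vector model when $V_1,V_2$ satisfy \eqref{V}. In particular, the canonical Green--Kubo conductivity of \cite{BBO} is infinite in $d=2$.
\end{theorem}

We do not remove the $\log\log$ factors, and the proof covers neither $\gamma=0$ nor potentials of quartic growth.

We use the resolvent method of \cite{LQSY}. It has given logarithmic superdiffusivity for lattice gases \cite{LRY} and for diffusions in Gaussian fields \cite{TV,CHT}; see also \cite{Mo} for recent work on exclusion. Our starting point is an idea of Feltes and Weber \cite{FW}, who studied a particle in a dynamic Gaussian environment: when the dissipative part of the generator dominates the renormalisation, the first upper and lower truncations of the resolvent equation already have the same order. In \eqref{AW} this corresponds to finite $\nu$. We accordingly test the resolvent equation against a single function, bilinear in $p$ and $q$.

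Three difficulties are absent from \cite{FW}. The noise does not act on $q$, so functions of $q$ must first be converted into functions of $p$ by means of $\A$. The law of $q$ is non-Gaussian and has long-range correlations; Proposition \ref{dec} is our substitute for a chaos expansion. Finally, the product of strain and temperature has to be removed using the sound waves. The replacements scale by scale follow the second-order Boltzmann--Gibbs principle of \cite{GJ}. Appendix \ref{AppB} uses block spins, as in \cite{GK}, and a compactness argument in the spirit of \cite{AL}.

\subsection{Structure of the paper}
Section \ref{S2} introduces the resolvent equation and proves the upper bound in Theorem \ref{T1}. Section \ref{S3} describes the operations on local functions, and Section \ref{S4} iterates them over scales. Sections \ref{S5} and \ref{S6} prove Theorems \ref{T1} and \ref{T2}. Appendix \ref{AppA} states the results we quote, and Appendix \ref{AppB} proves the estimates on the Gibbs measure.

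\section{Setting and preliminaries}\label{S2}

Throughout, $\ell=\lambda^{-1/2}$ is large, $\Lambda=\log\ell$, and $N$ is large depending on $\lambda$. Positive constants $c,C,\delta$ depend only on $V$ and $\gamma$. We write
\[
a\lesssim b\quad\text{if}\quad a\le C\Lambda^Cb+\ell^Ce^{-\Lambda^2}.
\]
The norms of $L^2(\mu)$ and $L^n(\mu)$ are $\|\cdot\|$ and $\|\cdot\|_n$, and $|\cdot|$ is the Euclidean norm of a sequence. The translate of a function $f$ by $x$ is $f_x$, and $f[w]=\sum_xw(x)f_x$. Set $\epsilon_x=p_x^2-1$ and $B_r=[-r,r]^2\cap\Z^2$.

A function has \emph{range} $r$ if it depends only on the momenta and gradients in $B_r$. It is \emph{tame} if, in addition, it is smooth, polynomial in $p$ of bounded degree, and each of its derivatives (order zero included) is bounded by $Cr^C(1+\max_{B_r}|p_x|+\max_{B_r}|\nabla_bq|)^C$, with $C$ depending on the order. The local functions below arise from $V$ by boundedly many operations that preserve tameness, so these constants are uniform.

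By Lemma \ref{BL}, for $n\ge2$ and centred tame $f$ of range $r$,
\begin{equation}\label{mom}
\Big\|\sum_b\beta_b\nabla_bq\Big\|_n\le C\sqrt n\,|\beta|,\qquad \|f[w]\|_n\le Cn^Cr^C|w|.
\end{equation}
If $\|X\|_m\le m^ax$ for all $m\ge2$, then splitting on the event $|X|\le e^2(4n)^ax$ gives
\begin{equation}\label{prod}
\|FX\|\le C_an^ax\big(\|F\|+e^{-n}\|F\|_4\big),\qquad n\ge2.
\end{equation}
Estimates written with $\lesssim$ use $n=\Lambda^2$. The next lemma is proved in Appendix \ref{AppB}.

\begin{lemma}\label{FF}
If each $F^x$ is centred and depends only on the momenta and gradients in $x+B_r$, then $\|\sum_xF^x\|^2\le Cr^2\sum_x\|F^x\|^2$.
\end{lemma}

An \emph{$s$-kernel} is a function $w$ supported in $B_{12s}$ with $\sup|w|\le Cs^{-2}$ and $\sup|\nabla w|\le Cs^{-3}$. Let $\omega(K)\in[0,8]$ be the symbol of the lattice operator $-\Delta$. Following \cite{Ba}, for integer $s$ define
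\[
\hat\psi_s(K)=\Big(\frac{\sin s\vartheta}{s\sin\vartheta}\Big)^{10},\qquad \sin^2\vartheta=\omega(K)/8 .
\]
This is a polynomial in $\omega$ of degree less than $5s$, and it is bounded by $C(1+s|K|)^{-10}$. Thus $\psi_s$ is an even $s$-kernel of mass one, supported in $B_{5s}$, with $\sup|\nabla^j\psi_s|\le Cs^{-2-j}$ for $j\le3$. Dividing by $\omega$ shows that
\begin{equation}\label{lap}
\psi_s-\psi_{2s}=-\Delta\phi_s,\qquad \operatorname{supp}\phi_s\subset B_{10s},\qquad \sup|\nabla^j\phi_s|\le Cs^{-j}\quad(j\le3).
\end{equation}

Let $u=(\lambda-\Ll^*)^{-1}\J$, $\uu(F)=\E[uF]$ and $\kk=1+\hat\kappa_N(\lambda)^{1/2}$. As $\A$ is skew-adjoint,
\[
\|u\|_{(1)}^2:=\lambda\|u\|^2+\frac\gamma2\sum_b\|u^b-u\|^2=\E[u\J]=N^2\hat\kappa_N(\lambda).
\]
Since $u$ is translation invariant, for every bond $b$ and tame $G$ we get
\begin{equation}\label{res}
\|u\|\le N\ell\kk,\qquad\|u^b-u\|\le C\kk,\qquad \uu\big((\lambda-\Ll)G\big)=\E[\J G].
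\end{equation}
Moreover $u$ is even under $(q,p)\mapsto(-q,-p)$ and odd under the point reflection $(q_x,p_x)\mapsto(q_{-x},p_{-x})$. A translation invariant quadratic form in $q$ is even under this reflection, and so is $\sum_x\epsilon_x$. Consequently
\begin{equation}\label{sym}
\uu(\epsilon_0)=0,\qquad \uu(\xi)=0\quad\text{for every polynomial $\xi$ of degree at most 2 in }\nabla q.
\end{equation}

For a function $m$ let $\hat C_m(K)=\sum_xe^{iK\cdot x}\Cov(m,m_x)$. Lemma \ref{FF} gives $\hat C_\sigma\le C$. For $v\in L^2(\mu)$, the field $\pi_y=\E[vp_y|q]$ satisfies $\E\langle\pi,(\lambda-\Delta)\pi\rangle\le C\|v\|_{(1)}^2$. Hence
\begin{equation}\label{up}
|\E[v\J]|\le C\|v\|_{(1)}\Big(\sum_K\frac{\hat C_\sigma(K)}{\lambda+\omega(K)}\Big)^{1/2}\le CN\sqrt\Lambda\,\|v\|_{(1)}.
\end{equation}
Taking $v=u$ proves the upper bound in Theorem \ref{T1}, and shows that $\kk\le C\sqrt\Lambda$.

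\section{Operators on local functions}\label{S3}

Let $\Pi_R$ be the average over permutations of the momenta in $B_R$. Let $H_n$ be the normalised Hermite polynomials, and set $c_n(F)=\sum_y\E[FH_n(p_y)|q]$ for $n\ge1$. We call $F$ \emph{kinetic} if $\E[F|q]=0$, and \emph{balanced} if in addition $\E c_n(F)=0$ for all $n$.

\begin{lemma}\label{Hoef}
If $F$ is balanced and has range $r\le R$, then $\|(\Pi_RF)[w]\|\le Cr^2R^{-1}\|F\|\,|w|$.
\end{lemma}
\begin{proof}
Given $q$, decompose $F$ orthogonally according to the number $d\ge1$ of sites that appear in a product of Hermite polynomials. On the $d$-th component, $\Pi_R$ multiplies the squared norm by at most $\binom{|B_r|}d/\binom{|B_R|}d\le C(r/R)^{4}$ if $d\ge2$. Lemma \ref{FF} then bounds the contribution of these components. The component $d=1$ contributes
\[
|B_R|^{-1}\sum_{n,y}H_n(p_y)\;c_n(F)\big[w\mathbf 1_{y+B_R}\big].
\]
These terms are orthogonal, and $\sum_n\|c_n(F)\|^2\le Cr^2\|F\|^2$. By Lemma \ref{FF} the squared norm is at most $CR^{-2}r^4\|F\|^2|w|^2$.
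\end{proof}

For a function of $q$, let $E_R$ be the conditional expectation that resamples the displacements in $B_{R-1}$. Parity of such a function refers to $q\mapsto-q$. The following two results are proved in Appendix \ref{AppB}.

\begin{proposition}\label{dec}
There are integers $L,r_0$ with the following property. Let $F=F(q)$ be tame, odd or even, of range $r\ge r_0$, and let $r_j=L^jr$ with $r_J\le C\ell$. Then
\[
F=\sum_{j<J}(\xi_j+g_j)+F_J,\qquad F_0=F,\quad F_{j+1}=E_{r_{j+1}}(F_j-\xi_j),\quad g_j=F_j-\xi_j-F_{j+1},
\]
where $\xi_j$ is a polynomial of degree at most $2$ in $\nabla q$, of range $2r_j$, and
\[
\|F_j\|+\|\xi_j\|\le C(r/r_j)^{5/2}\|F\|.
\]
All terms are tame, have the parity of $F$, and are fixed by the symmetries of the square that fix $F$. If $F$ is odd, then $\xi_j=\sum_b\beta_b\nabla_bq$ with $|\beta|\le C(r/r_j)^{5/2}\|F\|$. If $F$ is even and centred, one may instead take all $\xi_j=0$, with the exponent $3/2$ in place of $5/2$.
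\end{proposition}

\begin{lemma}\label{Pois}
Let $F=F(q)$ be tame of range at most $R/2$, and let $g=F-E_RF$. There are tame functions $Z_y(q)$, $y\in B_{R-1}$, and $\Gamma_{y,b}(q)$, $b\subset B_R$, such that $g=\sum_y(Z_y\partial_yU-\partial_yZ_y)$ and
\begin{equation}\label{corr}
g=-\A(p\cdot Z)+\Theta+\Omega,\quad \Theta=\sum_y\partial_yZ_y\,(\epsilon_y-p_yp_{y+e_1}),\quad \Omega=\sum_b\nabla_bp\sum_{y\notin b}\Gamma_{y,b}\,p_y .
\end{equation}
With $Z$ extended by zero and Euclidean norms in the indices,
\[
R^{-1}\|Z\|+\|\nabla Z\|+\|(\partial_yZ_y)_y\|+R^{-1}\|\Gamma\|\le C\|F\|.
\]
The function $\mm=\sum_y\partial_yZ_y$ has the parity and the lattice symmetries of $F$, and $\|\mm\|\le CR\|F\|$.
\end{lemma}

Note that $\Omega$ and $\Theta-\E[\mm]\epsilon_0$ are balanced, and that $\E[gX]=\E\sum_yZ_y\partial_yX$ for every tame $X(q)$. We apply the lemma to $F_j-\xi_j$ with $R=r_{j+1}$, and denote the output by $Z_j,\Theta_j,\Omega_j,\mm_j$.

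\section{Iterative analysis of the resolvent equation}\label{S4}

\begin{lemma}\label{elem}
\begin{enumerate}
\item[(i)] If $F^b=-F$, then $|\uu(F)|\le C\kk\|F\|$. If $\Pi_sF=0$, then $|\uu(F)|\le C\kk s^2\|F\|$.
\item[(ii)] If $F$ has range $s$, then $|\uu(F)|\le C\kk\ell s\|F\|$.
\item[(iii)] Let $G$ be tame, odd in $p$, and depend only on the momenta in $B_s$. With $d(G)=\sum_b\|G^b-G\|$,
\[
|\uu(\A G)|\le C\min\Big\{\kk\big(s\|G\|+d(G)\big),\ \sqrt\Lambda\big(s\|G\|/\ell+d(G)\big)\Big\}.
\]
\item[(iv)] For finitely many functions $m^j(q)$ and weights $w^j$,
\[
\Big|\sum_j\uu\big(m^j\epsilon[w^j]\big)\Big|\le C\kk\sqrt\Lambda\,\sup_K\sum_j|\hat w^j(K)|\,\hat C_{m^j}(K)^{1/2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{res} and Lemma \ref{gap}. For (ii), centre $F$, write $\uu(F)=N^{-2}\uu(\sum_xF_x)$ and use Lemma \ref{FF}.

For (iii), \eqref{res} gives $\uu(\A G)=\lambda\uu(G)-\gamma\uu(\Ss G)-\E[\J G]$. Translates of $G$ at distance greater than $2s$ are orthogonal, so the first two terms are at most $C\kk(s\|G\|/\ell+d(G))$. Only the terms of $\J$ with $x\in B_s$ contribute to $\E[\J G]$, which is therefore at most $Cs\|G\|$. Alternatively, apply \eqref{up} to $v=\sum_xG_x$, for which $\|v\|_{(1)}\le CN(s\|G\|/\ell+d(G))$.

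For (iv), the field $\theta_y=\E[u\epsilon_y|q]$ is stationary, and centred by \eqref{sym}. By \eqref{res} and Bessel's inequality, $N^{-2}\sum_K(\lambda+\omega)\hat C_\theta\le C\kk^2$. Hence $N^{-2}\sum_K\hat C_\theta^{1/2}\le C\kk\sqrt\Lambda$. It remains to note that
\[
|\uu(m\epsilon[w])|=|\E[m\,\theta[w]]|\le N^{-2}\sum_K|\hat w|\,(\hat C_m\hat C_\theta)^{1/2}.\qedhere
\]
\end{proof}

The next lemma contains the two steps that we iterate.

\begin{lemma}\label{steps}
Suppose $\|X\|_m\le x\sqrt m$ for all $m\ge2$, and let $n\ge2$.

(a) Let $F$ be tame and balanced, of range $r\le s$, and let $\varphi$ be an $s$-kernel. If $X$ does not depend on the momenta in $B_{20s}$, then
\[
\big|\uu\big((F-\Pi_sF)[\varphi]\,X\big)\big|\le C\kk x\sqrt n\,\log(2s)\,r^2\big(\|F\|+e^{-n}s^C\big).
\]

(b) In the setting of Lemma \ref{Pois}, if $X=X(q)$ is tame, then
\[
\big|\uu\big(gX-\Theta X-(p\cdot Z)\A X\big)\big|\le C\kk x\sqrt n\,R^2\big(\|F\|+e^{-n}R^C\big).
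\]
\end{lemma}
\begin{proof}
(a) Write $F-\Pi_sF$ as the sum of $F-\Pi_rF$ and at most $C\log(2s)$ terms $\Pi_{t'}F-\Pi_tF$ with $t/2\le t'<t\le s$. Let $F'$ be one of these, with $t=r$ for the first. Cut $\varphi$ into $C(s/t)^2$ pieces $\varphi'$ supported on squares of side $t$, so that $|\varphi'|\le Cts^{-2}$. The symmetrisation of $F'[\varphi']X$ over a translate of $B_{2t}$ vanishes. By Lemmas \ref{FF} and \ref{Hoef}, $\|F'[\varphi']\|\le Cr^2s^{-2}\|F\|$. Apply Lemma \ref{elem}(i) and \eqref{prod} to each piece, and sum.

(b) By \eqref{corr}, the argument of $\uu$ equals $-\A G+\Omega X$ with $G=(p\cdot Z)X$. We have $\|G\|=\|\,|Z|X\|$ and $d(G)\le CR\|\,|\nabla Z|X\|$, so the first bound of Lemma \ref{elem}(iii) applies. The $b$-th term of $\Omega X$ is odd under the exchange across $b$, whence $|\uu(\Omega X)|\le C\kk R\|\,|\Gamma|X\|$. Conclude with \eqref{prod}.
\end{proof}

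Fix a direction $i$ and write $\eta_x=\nabla_iq_x$. From now on $\rho$ is a power of two in $[\sqrt\ell,\ell]$. A \emph{$\rho$-field} is a function
\[
\Phi=X[\psi_{2^{-10}\rho}],\quad X=\eta[\beta],\qquad\beta\text{ odd},\quad\operatorname{supp}\beta\subset B_{3\rho}\setminus B_{\rho/2},\quad|\beta|\le C,\quad|\nabla\beta|\le C/\rho .
\]
Both $\Phi$ and $\A\Phi$ are even under the reflection $x\mapsto e_i-x$, while $u$ is odd.

\begin{proposition}\label{crude}
Let $F$ be tame of range $r$. If $r\le4\ell$, then $|\uu(F)|\lesssim\kk r^2\|F\|$. If $\Phi$ is a $\rho$-field and $r\le2^{-11}\rho$, then
\[
|\uu(F\Phi)|\lesssim\kk r^2\|F\|,\qquad\text{and}\qquad|\uu(F\A\Phi)|\lesssim\kk\rho^{-1}r^2\|F\|\quad\text{if $F$ is kinetic}.
\]
\end{proposition}
\begin{proof}
First let $F$ be kinetic. We may replace it by its odd part under $x\mapsto e_i-x$, which is balanced. For the first claim, write $\uu(F)=\uu(F[\psi_s])$ with $s=\lceil5\ell\rceil$. Lemma \ref{steps}(a) with $X=1$ replaces $F$ by $\Pi_sF$. By Lemma \ref{Hoef}, $\|(\Pi_sF)[\psi_s]\|\le Cr^2s^{-2}\|F\|$, and Lemma \ref{elem}(ii) finishes the estimate.

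For the second claim, write $\uu(F\Phi)=\uu(F[\psi_s]X)$ with $s=2^{-10}\rho$, and use Lemma \ref{steps}(a) again. The remainder $(\Pi_sF)[\psi_s]X$ is kinetic, has range $4\rho$, and has norm $\lesssim r^2\rho^{-2}\|F\|$. So the first claim applies to it. The third claim is identical with $\A X$ in place of $X$, since $\|\A X\|_m\le C\sqrt m/\rho$.

It remains to treat $F=F(q)$. In the first claim only the even part of $F$ contributes. Apply Proposition \ref{dec} with $r_J$ of order $\ell$. The $\xi_j$ do not contribute, by \eqref{sym}. By Lemma \ref{steps}(b) and the kinetic case applied to $\Theta_j$,
\[
|\uu(g_j)|\lesssim\kk r_j^2(r/r_j)^{5/2}\|F\|\le\kk r^2\|F\|.
\]
There are at most $C\Lambda$ values of $j$, and Lemma \ref{elem}(ii) handles $F_J$.

In the second claim only the odd part contributes. Stop at the last $r_J\le2^{-11}\rho$. Now $\xi_j\Phi$ is quadratic, so \eqref{sym} applies again. Lemma \ref{steps}(b) reduces $g_j\Phi$ to $\Theta_j\Phi$ and $(p\cdot Z_j)\A\Phi$, which the kinetic case covers because $r_{j+1}\le\rho$. Finally, apply the first claim to $F_J\Phi$.
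\end{proof}

For a product of two centred local functions, each averaged against an $s$-kernel, Proposition \ref{crude} gives no decay in $s$. The next result gains a power of $s$ once the conserved components of one factor are removed. Let $W=\sum_j\big(V(\nabla_jq_0)-\E V(\nabla_jq_0)\big)$.

\begin{proposition}\label{fast}
Let $\Phi$ be a $\rho$-field, $s\le2^{-20}\rho$, and let $w,w'$ be $s$-kernels. Let $f,f'$ be centred and tame, of range $r\in[r_0,s]$. Put $T(h)=\uu(h[w]\,f'[w']\,\Phi)$ and $\mathsf b=\kk r^Cs^{-\delta}$.
\begin{enumerate}
\item[(a)] If $f$ is balanced, then $|T(f)|\lesssim\mathsf b$.
\item[(b)] If $f=f(q)$ is odd and $f'$ is even in $p$, then $|T(f-\alpha\cdot\nabla q_0)|\lesssim\mathsf b$ for some $\alpha\in\R^2$ with $|\alpha|\le Cr\|f\|$. This vector is fixed by the symmetries of the square that fix $f$.
\item[(c)] If $f=f(q)$ is even and $f'$ is even in $p$, then $|T(f-\bar c\,\epsilon_0)|\lesssim\mathsf b$ for some $\bar c\in\R$.
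\end{enumerate}
The coefficients depend only on $f$ and $s$. For large $s$, one has $\alpha=ae_j$ with $a\ge c$ independent of $j$ when $f=V'(\nabla_jq_0)$, and $\bar c\ge-1/4$ when $f=W$.
\end{proposition}
\begin{proof}
By Proposition \ref{crude}, \eqref{mom} and \eqref{prod}, every tame $h$ of range at most $s$ satisfies
\begin{equation}\label{basic}
|T(h)|\lesssim\kk r^Cs\|h[w]\|.
\end{equation}
In each part we take $R$ to be a small power of $s$. If $R<Lr$, the claim follows from \eqref{basic} with zero coefficients, so assume $R\ge Lr$.

(a) Lemma \ref{Hoef} and \eqref{basic} give $|T(\Pi_Rf)|\lesssim\kk r^C/R$. Let $h=f-\Pi_Rf$. For each $x$, write $f'[w']=Y^x+\tilde Y^x$, where $\tilde Y^x$ collects the translates of $f'$ by points of $x+B_{2R}$. Then $Y^x$ does not depend on the momenta in $x+B_R$, and Lemma \ref{elem}(i) gives $|\uu(h_xY^x\Phi)|\le C\kk R^C/s$. By Lemma \ref{FF}, $\sum_xw(x)h_x\tilde Y^x$ has standard deviation at most $CR^Cs^{-3}$. Since $\uu(\Phi)=0$, Proposition \ref{crude} bounds its contribution by $\kk R^C/s$. Hence $|T(f)|\lesssim\kk(r^C/R+R^C/s)$, which proves (a).

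(b), (c) Apply Proposition \ref{dec} up to the last $r_J\le R$, with $\xi_j=0$ in case (c). By \eqref{basic} and Lemma \ref{FF}, $|T(F_J)|\lesssim\kk r^CR^{-1/2}$. In case (b), let $\alpha_k$ be the sum of the coefficients of $\sum_j\xi_j$ over the bonds of direction $k$. Then $|\alpha|\le C\sum_jr_j(r/r_j)^{5/2}\|f\|\le Cr\|f\|$. The function $h=\sum_j\xi_j-\alpha\cdot\nabla q_0$ is a sum of differences of translates, so $\|h[w]\|\le CR^Cs^{-2}$ and \eqref{basic} applies.

Use \eqref{corr} for each $g_j$. Part (a), with $R$ in place of $r$, covers $\Omega_j$ and $\Theta_j-\E[\mm_j]\epsilon_0$. Set $\bar c=\sum_j\E\mm_j$, which vanishes in case (b). Write $p\cdot Z_j=h+zp_0$, where $z=\E\sum_yZ_{j,y}$, so that $h$ is balanced and odd in $p$. Since $\|(\A p_0)[w]\|\le Cs^{-2}$, \eqref{basic} covers $z\A p_0$. With $G=h[w]f'[w']\Phi$,
\[
T(\A h)=\uu(\A G)-\uu\big(h[w](\A f')[w']\Phi\big)-\uu\big(h[w]f'[w']\A\Phi\big).
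\]
Here $\|G\|\le CR^Cs^{-2}$ and $d(G)\le CR^C/s$, so Lemma \ref{elem}(iii) bounds the first term. Part (a) bounds the second, and Proposition \ref{crude} the third. The total error is $\lesssim\kk(R^Cs^{-\delta}+r^CR^{-1/2})$. This proves (b) and (c), with a smaller $\delta$.

For $f=V'(\nabla_jq_0)$, choose the two decompositions to be mirror images in the diagonal. Symmetry then gives $\alpha=ae_j$. Let $X=\sum_j(\nabla_jq)[\nabla_j\psi_s]$. Gibbs integration by parts gives
\[
\E\Big[X\sum_jV'(\nabla_jq)[\nabla_j\psi_s]\Big]=|\nabla\psi_s|^2\asymp s^{-4}.
\]
Insert the decomposition. Each translate of each $g_k$ has covariance at most $CR^C\sup|\Delta\psi_s|$ with $X$, so together they contribute $O(R^Cs^{-5})$. The other errors are $o(s^{-4})$ by Cauchy--Schwarz. Thus $a\|X\|^2=(1+o(1))|\nabla\psi_s|^2$, and \eqref{mom} gives $a\ge c$.

For $f=W$, integration by parts gives $\E\mm_j=\E[Z_j\cdot\partial U]=\E[g_jU]$. Therefore
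\[
\bar c=\Cov(W-F_J,U)\ge N^{-2}\Var U-CR^{-1/2}
\]
by Lemma \ref{FF}.
\end{proof}

We can now estimate the coupling of strain to temperature.

\begin{proposition}\label{cubic}
Let $s_1$ be a power of two of order $\Lambda^{A}$, with $A$ a sufficiently large constant. If $\Phi^\rho$ is a $\rho$-field for each $\rho$, then
\[
\Big|\sum_\rho\uu\big(\eta[\psi_{s_1}]\,\epsilon[\psi_{s_1}]\,\Phi^\rho\big)\Big|\le C\kk\sqrt\Lambda\log\Lambda .
\]
\end{proposition}
\begin{proof}
Write $\Phi=\Phi^\rho=\eta[\beta']$. Here $\beta'$ is odd and supported in $B_{4\rho}$, with $|\beta'|\le C$ and $|\nabla\beta'|\le C/\rho$. Set $I_\rho(w)=\uu(\eta_0\Phi\,\epsilon[w])$. Lemma \ref{BL} and \eqref{mom} give
\begin{equation}\label{HS}
\Var\sum_{x,y}M_{xy}\eta_x\eta_y\le C\sum_{x,y}|M_{xy}|^2.
\end{equation}
Hence the function $\eta_x(\Phi_0-\Phi_x)$ has $\hat C\le C|x|^2/\rho^2$. For even $s$-kernels $w,w'$, Lemma \ref{elem}(iv) then yields
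\begin{equation}\label{shift}
\big|\uu(\eta[w]\epsilon[w']\Phi)-I_\rho(w*w')\big|\le C\kk\sqrt\Lambda\,s/\rho .
\end{equation}
It therefore suffices to bound $\sum_\rho I_\rho(\psi_{s_1}*\psi_{s_1})$. Telescope $\psi_s*\psi_s$ over dyadic $s$ from $s_1$ to $\rho/s_1$.

\emph{The last term.} As $\beta'$ is odd,
\[
\sum_x\varphi(x)\eta_x\Phi_x=\frac12\sum_{x,y}\big(\varphi(x)-\varphi(y)\big)\beta'(y-x)\eta_x\eta_y .
\]
By \eqref{HS}, $\hat C_{\eta_0\Phi}(K)\le C\min(1,\rho|K|)^2$. Moreover $\sum_\rho\hat\psi_{\rho/s_1}(K)^2\min(1,\rho|K|)\le C\log s_1$. Lemma \ref{elem}(iv) gives
\[
\Big|\sum_\rho I_\rho(\psi_{\rho/s_1}*\psi_{\rho/s_1})\Big|\le C\kk\sqrt\Lambda\log s_1 .
\]

\emph{The increments.} These are $I_\rho(w*w')$ with $w=\psi_s-\psi_{2s}$, $w'=\psi_s+\psi_{2s}$ and $s_1\le s<\rho/s_1$. Let $v=\nabla_i^*\phi_s$. By \eqref{lap}, $\sum_j(\nabla_jq)[\nabla_jv]=\eta[w]$, and $v/s$, $\nabla_jv$ and $s\nabla_jw'$ are $s$-kernels.

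Let $\mathsf e=\epsilon_0/2+W$ be the centred local energy and $\mathsf j^j=V'(\nabla_jq_0)p_{e_j}$. Energy conservation reads $\A\mathsf e[w']=-\sum_j\mathsf j^j[\nabla_jw']$. For $G=p[v]\,\mathsf e[w']\,\Phi$ we obtain
\[
\sum_jV'(\nabla_jq)[\nabla_jv]\,\mathsf e[w']\,\Phi=-\A G-\sum_j\mathsf j^j[\nabla_jw']\,p[v]\,\Phi+p[v]\,\mathsf e[w']\,\A\Phi .
\]
Apply $\uu$. We have $\|G\|+d(G)\le C/s$, so the second bound of Lemma \ref{elem}(iii) makes the first term on the right $\lesssim1/s$. The second is $\lesssim\kk s^{-\delta}$ by Proposition \ref{fast}(a), since $\mathsf j^j$ is balanced. The third is $\lesssim\kk s/\rho$ by Proposition \ref{crude}.

On the left, Proposition \ref{fast}(b) replaces $V'(\nabla_jq)$ by $a\nabla_jq$, and then (c) replaces $\mathsf e$ by $(\frac12+\bar c)\epsilon$. As $a(\frac12+\bar c)\ge c$, we conclude with \eqref{shift} that $|I_\rho(w*w')|\lesssim\kk s_1^{-\delta}$. There are at most $C\Lambda^2$ pairs $(s,\rho)$, so their sum is at most $C\kk$ when $A$ is large.
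\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

Only the lower bound remains. Let $s_0=\Lambda^{A_0}$ and let $s_1$ be a power of two of order $\Lambda^{A}$. First $A_0$ and then $A$ are chosen large. The exponents in Section \ref{S4} do not depend on them. Write $\psi=\psi_{s_1}$.

\emph{Step 1: the test function.} Let $\zeta$ be smooth and radial, equal to $1$ on $\{|x|\le1\}$ and to $0$ on $\{|x|\ge2\}$. Set
\[
\chi=\psi*\sum_\rho\psi_{2^{-10}\rho}*\zeta(\cdot/\rho),\qquad\Psi_x=\tfrac12\big((\chi*q)_{x+e_1}-(\chi*q)_{x-e_1}\big),\qquad G=p_0\Psi_0 .
\]
Then $\chi(0)$ is the number of values of $\rho$, so $\chi(0)\ge c\Lambda$. Also $|\chi|\le C\ell$, $|\nabla\chi|\le C\sqrt\Lambda$ and $|\nabla^2\chi|\le C$. By \eqref{mom}, $\frac12(\Psi_0+\Psi_{e_1})$ differs from $\nabla_1(\chi*q)_0$ by $O(1)$ in $L^2$. The symmetry between the two directions and integration by parts give
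\[
-\E[\J G]=\E[\sigma_0\Psi_0]=\frac12\sum_i\E\big[V'(\nabla_iq_0)\nabla_i(\chi*q)_0\big]+O(1)=\frac12\Big(\chi(0)-N^{-2}\sum_x\chi(x)\Big)+O(1).
\]
The right-hand side is at least $c\Lambda$.

We compare this with $\uu((\lambda-\Ll)G)$. The translates of $G$ are orthogonal, so $\lambda|\uu(G)|\le C\kk$. Summation by parts and Lemma \ref{elem}(i) give $|\uu(\Ss G)|\le C\kk\sqrt\Lambda$. The kernel of $\Psi$ is odd, so $\sum_xp_x\A\Psi_x=0$. Thus \eqref{res} implies
\begin{equation}\label{main}
c\Lambda\le C\kk\sqrt\Lambda+\sum_i\big|\uu\big(V'(\nabla_iq_0)\nabla_i\Psi_0\big)\big| .
\end{equation}
Fix $i$. We have $\nabla_i\Psi_0=\Phi[\psi]$ with $\Phi=\sum_\rho\Phi^\rho$, where both $\Phi^\rho$ and $\Phi^\rho[\psi]$ are $\rho$-fields. The supports of their coefficients have bounded overlap. Hence $\|\Phi\|_m+\|\Phi[\psi]\|_m\le C\sqrt{\Lambda m}$.

\emph{Step 2: from displacements to momenta.} Apply Proposition \ref{dec} to $V'(\eta_0)$, with $r=r_0$ and $r_J$ of order $s_0$. The $\xi_j$ do not contribute, by \eqref{sym}. Proposition \ref{crude} gives
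\[
|\uu(F_J\Phi[\psi])|\lesssim\kk s_0^{-1/2},\qquad|\uu((p\cdot Z_j)\A\Phi[\psi])|\lesssim\kk s_0^C\ell^{-1/2}.
\]
Their sum is at most $C\kk$ for large $A_0$. In Lemma \ref{steps} and \eqref{prod} we now take $n$ to be a large multiple of $\log\Lambda$. This makes the terms containing $e^{-n}$ negligible, because all the ranges involved are powers of $\Lambda$. Since $\sum_jr_j^2r_j^{-5/2}\le C$, Lemma \ref{steps}(b) yields
\[
\uu\big(V'(\eta_0)\Phi[\psi]\big)=\sum_{j<J}\uu\big(\Theta_j[\psi]\,\Phi\big)+O\big(\kk\sqrt{\Lambda\log\Lambda}\big).
\]

\emph{Step 3: averaging the momenta.} Each $\mm_j$ is odd, so $\Theta_j$ is balanced. By Lemma \ref{steps}(a), we may replace all the $\Theta_j$ by $\Pi_{s_1}\Theta_j$ at a total cost $C\kk\sqrt\Lambda(\log\Lambda)^{3/2}$.

Let $P=\Pi_{s_1}(p_0p_{e_1})$, so that $\|P\|\le Cs_1^{-2}$. The functions $(\Pi_{s_1}\Theta_j)[\psi]$ and $\mm_j[\psi](\epsilon[\psi]-P)$ have the same image under $\Pi_{6s_1}$. By Lemmas \ref{FF}, \ref{Hoef} and \ref{Pois}, both have norm at most $Cr_j^{-1/2}s_1^{-2}$. Lemma \ref{elem}(i) and \eqref{prod} allow us to replace the first by the second, at a total cost $C\kk\sqrt{\Lambda\log\Lambda}$. Proposition \ref{crude} gives $|\uu(\mm_j[\psi]P\Phi)|\lesssim\kk/s_1$. We are left with
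\[
\sum_{j<J}\sum_\rho\uu\big(\mm_j[\psi]\,\epsilon[\psi]\,\Phi^\rho\big).
\]

\emph{Step 4: conclusion.} The function $\mm_j$ is fixed by the reflection in the axis $\R e_i$. Proposition \ref{fast}(b) therefore replaces it by $\alpha_j\eta_0$, where $|\alpha_j|\le Cr_j\|\mm_j\|\le Cr_j^{-1/2}$. The total error is $\lesssim\kk s_0^Cs_1^{-\delta}$, hence at most $C\kk$ for large $A$. As $\sum_j|\alpha_j|\le C$, Proposition \ref{cubic} bounds what remains by $C\kk\sqrt\Lambda\log\Lambda$. Inserting these estimates into \eqref{main} gives
\[
c\Lambda\le C\kk\sqrt\Lambda\,(\log\Lambda)^{3/2}.
\]
Thus $\hat\kappa_N(\lambda)\ge c\Lambda/(\log\Lambda)^3$ for small $\lambda$.\qed

\section{Proof of Theorem \ref{T2}}\label{S6}

Let $y(s)=N^{-1}\|\int_0^s\J\|$, so that $y(s)^2=2s\kappa_N(s)$. With $v=(t^{-1}-\Ll)^{-1}\J$, Dynkin's formula reads
\[
\int_0^s\J=t^{-1}\int_0^sv-v(s)+v(0)+M_s,\qquad \E M_s^2\le2sN^2\hat\kappa_N(1/t).
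\]
Also $\|v\|^2\le tN^2\hat\kappa_N(1/t)$. Hence $y(s)\le C\sqrt{t\log t}$ for $s\le t$, which is the upper bound.

By stationarity $y$ is subadditive, so $y(s)\le(s/t)y(t)+C\sqrt{t\log t}$ for all $s$. Therefore
\[
\hat\kappa_N(\lambda)=\frac{\lambda^2}2\int_0^\infty e^{-\lambda s}y(s)^2\,ds\le C\frac{\kappa_N(t)}{\lambda t}+C\lambda t\log t .
\]
Choose $\lambda t=c'(\log\log t)^{-3}$ with $c'$ small. The lower bound then follows from Theorem \ref{T1}.

We turn to the vector model. The dynamics preserves the compact level sets of $H$, so $C_c^\infty$ is a core and $\lambda\|u\|^2+\gamma\sum_b\|X_bu\|^2\le N^2\hat\kappa_N$. By the Poincar\'e inequality on the circle, any rotation of $\nabla_bp$ changes $u$ by at most $C\kk$ in $L^2$. The half turn is the exchange, so \eqref{res} holds. We use $d(G)=\sum_b\|X_bG\|$, and build the test function of Section \ref{S5} from the first component.

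The two components of $q$ are independent. Section \ref{S3} and Appendix \ref{AppB} hold with a component index added, and a function of one component is decomposed within that component. Mixed quadratic terms satisfy \eqref{sym} because $u$ is even under a sign change of either component.

The only further change is in Proposition \ref{cubic}, where $\epsilon$ now means $\epsilon^1=(p^1)^2-1$. We take $\mathsf e$ to be the energy of both components, so that $d(G)\le C/s$ still holds. Proposition \ref{fast}(c) replaces $\mathsf e$ by $(\frac12+\bar c_1)\epsilon^1+(\frac12+\bar c_2)\epsilon^2$, and we must replace $\epsilon^2$ by $\epsilon^1$. Consider $h=(\nabla_1p^1_0)^2-(\nabla_1p^2_0)^2$. It is odd under a quarter turn, so the argument used for $f-\Pi_Rf$ in Proposition \ref{fast}(a) gives $|T(h)|\lesssim\kk s^{-\delta}$. Since $h-2(\epsilon_0^1-\epsilon_0^2)$ is balanced, the replacement follows.\qed

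\appendix
\section{Technical lemmas I}\label{AppA}

We state here the results taken from the literature.

\begin{lemma}[\cite{BL,BE,AS}]\label{BL}
Let $\nu\propto e^{-\mathcal V}$ be a probability measure on $\R^m$ with $\operatorname{Hess}\mathcal V\ge Q>0$, where $Q$ is constant. Put $|DF|_Q^2=\langle DF,Q^{-1}DF\rangle$. Then
\[
\Var F\le\nu\langle DF,(\operatorname{Hess}\mathcal V)^{-1}DF\rangle,\quad\operatorname{Ent}F^2\le2\nu|DF|_Q^2,\quad\|F-\nu F\|_n\le C\sqrt n\,\big\||DF|_Q\big\|_n .
\]
\end{lemma}
For $U$ and its conditional measures we may take $\langle h,Qh\rangle=c|\nabla h|^2$.

\begin{lemma}[\cite{CLR}]\label{gap}
For every $F\in L^2(\mu)$, $\|F-\Pi_sF\|^2\le Cs^2\sum_{b\subset B_s}\|F^b-F\|^2$.
\end{lemma}

\begin{lemma}[\cite{FS,NS,GOS}]\label{CLT}
As $N\to\infty$, the law of $\nabla q$ converges weakly to the ergodic gradient Gibbs measure of zero tilt. Under this measure, for $f\in C_c^\infty(\R^2;\R^2)$, the variable $r^{-1}\sum_{x,i}f_i(x/r)\nabla_iq_x$ converges in law as $r\to\infty$ to a centred Gaussian. Its variance is $\bar a^{-1}\langle\operatorname{div}f,(-\Delta)^{-1}\operatorname{div}f\rangle$, for a constant $\bar a>0$.
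\end{lemma}
By \eqref{mom} and approximation in $L^2$, the convergence extends to differences of averages of $q$ over macroscopic rectangles.

\section{Technical lemmas II}\label{AppB}

Write $D_h=\sum_xh(x)\partial_x$. Let $F=F(q)$ have range at most $R/2$. For a function $h$ on $B_R$ with mean $\bar h$, write $h=\bar h+h'+h''$. Here $h'=\zeta_R(h-\bar h)$, and $\zeta_R$ is a cutoff equal to $1$ on $B_{R/2}$ and $0$ outside $B_{R-1}$, with slope at most $C/R$. By the Poincar\'e inequality, $R^{-1}|h'|+|\nabla h''|\le C|\nabla h|$, with norms taken over $B_R$.

Shift the integration variables by $h''$, which leaves $F$ unchanged. This gives $D_hE_RF=-\Cov_R(F,D_{h''}U_R)$, where $U_R$ is the energy of the bonds meeting $B_{R-1}$ and $\Cov_R$ is the conditional covariance. By Lemma \ref{BL},
\begin{equation}\label{RP}
|D_hE_RF|^2\le C\,E_R[F^2]\sum_{b\subset B_R}(\nabla_bh)^2 .
\end{equation}

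\begin{proof}[Proof of Lemma \ref{FF}]
Let $\bar F^x=\E[F^x|q]$, and let $E^x$ be $E_{2r}$ centred at $x$. The variables $F^x-\bar F^x$ are orthogonal at distance greater than $2r$. The variables $\bar F^x-E^x\bar F^x$ are orthogonal at distance greater than $4r$. Finally, \eqref{RP} gives
\[
\Big|D_h\sum_xE^x\bar F^x\Big|^2\le Cr^2|\nabla h|^2\sum_xE^x[(\bar F^x)^2],
\]
and Lemma \ref{BL} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Pois}]
Let $\mathcal G=\sum_{y\in B_{R-1}}(\partial_y^2-\partial_yU\,\partial_y)$. Given the other displacements, it has a spectral gap of at least $cR^{-2}$. Set $\phi=\int_0^\infty e^{t\mathcal G}g\,dt$ and $Z_y=\partial_y\phi$, so that $-\mathcal G\phi=g$.

First variations of the Langevin flow are bounded by the maximum principle, and those in interior directions decay like $e^{-ct/R^2}$. By Duhamel's formula and \eqref{V}, higher variations obey the same bounds up to powers of $R$. Hence $Z$ is tame, and so is $\phi$, since $E_R\phi=0$. The construction commutes with the symmetries. Bochner's identity gives
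\[
\sum_{y,z\in B_{R-1}}\|\partial_zZ_y\|^2+c\|\nabla Z\|^2\le\|g\|^2,
\]
and $\|Z\|\le CR\|\nabla Z\|$.

We also need derivatives in the boundary variables. Constants act trivially, and $|D_{h'}Z_y|^2\le CR^2|\nabla h|^2\sum_{z\in B_{R-1}}(\partial_zZ_y)^2$. Differentiating the equation gives
\[
-\mathcal GD_{h''}\phi=-D_hE_RF-\langle h'',(\operatorname{Hess}U)Z\rangle .
\]
By \eqref{RP}, the right-hand side is a linear functional of $h$, bounded by $C(E_R[F^2]^{1/2}+|\nabla Z|)|\nabla h|$. Use the spectral gap, and sum over a basis of functions $h$ that is orthonormal for $|\nabla h|$. We obtain coefficients $\tilde\Gamma$ such that
\[
D_hZ_y=\sum_{b\subset B_R}\tilde\Gamma_{y,b}\nabla_bh\quad\text{for all }h,\qquad\|\tilde\Gamma\|\le CR\|F\|.
\]

Let $p^{(y)}$ be $p$ with $p_y$ replaced by $p_{y+e_1}$. Then
\[
\A(p\cdot Z)+g=\sum_{y,z}(p_yp_z-\delta_{yz})\partial_zZ_y=\Theta+\sum_yp_y\sum_b\tilde\Gamma_{y,b}\nabla_bp^{(y)}.
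\]
If $y\in b$, then $\nabla_bp^{(y)}$ is a signed sum of at most four gradients of $p$ along a path around $y$. Regrouping the terms defines $\Gamma$.
\end{proof}

For Proposition \ref{dec} we need a decorrelation estimate. Fix a large integer $m$. Tile the annulus $B_{2r-1}\setminus B_r$ by $m$ concentric layers of rectangular cells with sides of order $r/m$, by discretising a fixed tiling of the continuum annulus. Let $M_k(q)$ be the average of $q$ over the $k$-th cell. Let $Y$ be the vector $(M_k)$ plus an independent standard Gaussian vector, projected orthogonally to the constants.

\begin{lemma}\label{mix}
Let $r$ be large depending on $m$. If $F(q)$ has range $r$ and $G(q)$ does not depend on the displacements in $B_{2r-1}$, then $|\E\Cov(F,G|Y)|\le Ce^{-cm}\|F\|\|G\|$, with $c,C$ independent of $m$. Moreover $\varphi(y)=\E[F|Y=y]$ satisfies $\E|\nabla\varphi(Y)|^2\le\|F\|^2$.
\end{lemma}
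\begin{proof}
Given $Y=y$, the gradients have the same law as under $\nu\propto e^{-\mathcal V}dq$, where $\mathcal V=U+\frac12\sum_k(M_k-y_k)^2$ and the additive constant in $q$ is now integrated as well. The Hessian of $\mathcal V$ is comparable to
\[
\mathcal E(h)=|\nabla h|^2+\sum_kM_k(h)^2 .
\]
By the Poincar\'e inequality on the cells, $\mathcal E(h)$ dominates $c(m/r)^2$ times the sum of $h^2$ over the annulus.

Let $\Delta_j$ be $B_r$ together with the first $j$ layers, and let $F^j$ be the $\nu$-expectation of $F$ given the displacements outside $\Delta_{2j}$. Then $F^j$ depends only on the displacements in $\Delta_{2j+1}$. Let $\zeta'$ be a cutoff that vanishes on $\Delta_{2j+1}$ and equals $1$ outside $\Delta_{2j+2}$, with slope at most $Cm/r$. Then $\mathcal E(\zeta'h)\le C\mathcal E(h)$.

As in \eqref{RP}, $D_hF^{j+1}$ is minus the conditional covariance of $F^j$ and $D_{\zeta'h}\mathcal V$. By Lemma \ref{BL}, the latter has conditional variance at most $C\mathcal E(h)$. A second application of Lemma \ref{BL} gives
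\[
\Var_\nu F^{j+1}\le C\big(\Var_\nu F^j-\Var_\nu F^{j+1}\big).
\]
So these variances decay geometrically, which proves the first claim. For the second, $\nabla\varphi=\Cov_\nu(F,M)$, and $\Cov_\nu(M)\le I$ by Lemma \ref{BL}.
\end{proof}

\begin{lemma}\label{RG}
There is $C_0$ such that the following holds for every even $L\ge8$, with $m=m(L)$, $r\ge r_0(L)$ and $N\ge N_0(r,L)$. Let $d\in\{1,2\}$, and let $F(q)$ have range $r$ and norm one. Then there is a polynomial $\xi$ of degree at most $d$ in the differences $M_k-M_{k'}$, with coefficients bounded in terms of $L$, such that
\[
\|E_{Lr}(F-\xi)\|\le C_0L^{-d-1}.
\]
\end{lemma}
\begin{proof}
Choose $m$ so that the factor $Ce^{-cm}$ in Lemma \ref{mix} is at most $L^{-3}$. Let $Y'$ be the analogue of $Y$ at scale $Lr/2$, with independent noise. Suppose the claim fails along a sequence $r_n\to\infty$, for functions $F_n$ and arbitrarily large $N_n$. By Lemma \ref{CLT} we may choose $N_n$ so that $(Y_n,Y_n')$ converges in law to a Gaussian vector $(Y_\infty,Y'_\infty)$. Because of the added noise, the densities converge uniformly to a positive limit.

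Let $\varphi_n(y)=\E[F_n|Y_n=y]$. By Lemma \ref{mix} and Rellich's theorem, a subsequence converges in $L^2_{loc}$ to some $\varphi$. The laws of $Y_n$ satisfy a uniform logarithmic Sobolev inequality, by Lemma \ref{BL}. Hence the variables $\varphi_n(Y_n)^2$ are uniformly integrable. Let $\pi$ be the projection of $\varphi$ onto polynomials of degree at most $d$, in $L^2$ of the law of $Y_\infty$. Then $\xi_n=\E[\pi(Y_n)|q]$ is an admissible polynomial.

By assumption there are $G_n$ of norm one, not depending on the displacements in $B_{Lr_n-1}$, such that $\E[(F_n-\xi_n)G_n]>C_0L^{-d-1}$. The compactness argument applies equally to $\varphi_n'(y)=\E[G_n|Y_n'=y]$; call a subsequential limit $\varphi'$. Apply Lemma \ref{mix} first with $Y_n$, and then with $Y_n'$. This gives
\[
\E[(F_n-\xi_n)G_n]=\E\big[(\varphi_n-\pi)(Y_n)\,\varphi_n'(Y_n')\big]+O(L^{-3}).
\]
The expectation on the right converges to $\E[(\varphi-\pi)(Y_\infty)\varphi'(Y'_\infty)]$.

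A linear function of $Y'_\infty$ tests the continuum free field against a mean-zero charge outside $[-L/2,L/2]^2$. The potential $h$ of this charge is harmonic in that square, so
\[
\|\nabla h\|_{L^2([-3,3]^2)}\le CL^{-1}\|\nabla h\|_{L^2(\R^2)}.
\]
Linear functions of $Y_\infty$ and $Y'_\infty$ therefore have correlation at most $C/L$. The function $\varphi-\pi$ lies in the Wiener chaoses of order at least $d+1$, so the limit is at most $(C/L)^{d+1}$. The constants here do not depend on $L$. For large $C_0$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dec}]
Fix $L$ with $C_0\le\sqrt L$ and iterate Lemma \ref{RG} with $d=2$. At each step, project $\xi_j$ onto the parity class of $F$ and average it over the symmetries that fix $F$. This preserves the bound. Each $M_k-M_{k'}$ has the form $\sum_b\beta_b\nabla_bq$ with range $2r_j$ and $|\beta|\le C$, which gives the bounds on $\xi_j$. Tameness holds uniformly in $j$, because $F_j=E_{r_j}(F-\sum_{k<j}\xi_k)$ is a single conditional expectation, whose derivatives are conditional cumulants.

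For even centred $F$, use $d=1$. The even part of $\xi$ is then a constant, and it can be dropped.
\end{proof}

\end{document}
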